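\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Wh}{Wh}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\SO{{\rm SO}}
\def\O{{\rm O}}
\def\GSp{{\rm GSp}}
\def\GSpin{{\rm GSpin}}
\def\GPin{{\rm GPin}}
\def\St{{\rm St}}
\def\sgn{{\rm sgn}}

\begin{document}

\title{The Structure of Bessel Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

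\begin{abstract}
We study the Bessel module of an arbitrary irreducible representation of a
$p$-adic general pin or orthogonal group as a module, and not only through its
irreducible quotients. Each of its Bernstein components is indecomposable, is
governed by a single irreducible representation, and has no endomorphisms other
than those given by the Bernstein centre. For generic $L$-packets of special
orthogonal groups, we determine all irreducible submodules in terms of Langlands
parameters and local epsilon factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies Bessel modules over a finite extension $k$ of $\mathbb{Q}_p$
by means of Mackey theory and the Bernstein centre. Let $\pi$ be an irreducible
representation of $\GSp_4(k)$, and $\psi$ a nondegenerate character of the
unipotent radical of the Siegel parabolic. Prasad and Takloo-Bighash \cite{PT}
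ask what the twisted Jacquet module $\pi_\psi$ is as a representation of the
torus $K^*$ fixing $\psi$. Their main local theorem lists its irreducible
quotients in terms of epsilon factors, for most $\pi$ in generic $L$-packets.
If $K$ is a field, this list determines the module. If $K$ is split, or if the
torus is replaced by an orthogonal group of higher rank, such a list leaves
open the submodules, the direct summands and the endomorphisms. We treat these
questions for every irreducible representation, in every rank and codimension,
with no condition on the central character or on $p$.

Most later work concerns quotients. Those for $\GSp_4$ were classified by
Roberts and Schmidt \cite{RS}. The Gross--Prasad conjecture for generic
$L$-packets of special orthogonal groups was proved by Waldspurger \cite{W} and
M{\oe}glin--Waldspurger \cite{MW}, and packets of Arthur type are studied by
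Chen, Chong and Wang \cite{CCW}. On the module itself, the split Bessel modules
of $\GSp_4$ were computed by R\"osner and Weissauer \cite{RW}. For generic
$L$-packets of special orthogonal groups, Jiang and Zhang \cite{JZ} showed that
the Bessel module on the smallest space for which it is nonzero is a
multiplicity free sum of discrete series from distinct Bernstein components.
Submodules in branching problems are discussed by Prasad \cite{P}. For
$(\GL_{n+1},\GL_n)$, Chan \cite{C} classified them and proved that each
Bernstein component of the restriction is indecomposable, building on work
with Savin \cite{CS}. Chan's theorem is the model for ours. Its proof uses the
Zelevinsky classification, for which we need no substitute.

Let $V$ be a nondegenerate quadratic space over $k$, and $G(V)=\GPin(V)$, a
central extension of $\O(V)$ by $k^*$. Let $\HH$ be the hyperbolic plane, and
suppose that $V=W\oplus D\oplus\HH^m$ with $D$ a line. The Bessel subgroup is
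$R=G(W)N$, where $N$ is the unipotent radical of the stabiliser of a maximal
isotropic flag in $\HH^m$. It comes with a generic character $\psi$ of $N$ fixed
by $G(W)$, cf.\ \cite[\S12]{GGP}. The \emph{Bessel module} $\pi_\psi$ of a smooth
representation $\pi$ of $G(V)$ is its space of $(N,\psi)$-coinvariants, a
representation of $G(W)$. For $m=0$ it is the restriction of $\pi$.

If $\dim V$ is odd, every irreducible representation of $\GSpin(V)$ extends to
$G(V)$. For $\dim V=5$ and $\dim W=2$, the group $\GSpin(V)$ is $\GSp_4(k)$ or
its rank 1 form, $\GSpin(W)=K^*$, and we are in the situation of \cite{PT}.

Write $\nu=|\det|$. An irreducible representation of $G(W)$ is a subquotient of
some $\tau_1\times\cdots\times\tau_n\rtimes\sigma_0$ with all factors
supercuspidal. We call $\sigma_0$ its \emph{core} and $n$ its \emph{rank}; both
are constant on Bernstein components. (See \S\ref{notation} for the
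conventions.) Here is the main theorem.

\begin{thm}\label{main}
Let $\pi$ be an irreducible representation of $G(V)$, and $Y$ a nonzero
Bernstein component of $\pi_\psi$. There are an irreducible representation
$\sigma_1$ of $G(W_1)$, where $W=W_1\oplus\HH^d$, and supercuspidal
representations $\tau_1,\dots,\tau_r$ of general linear groups, $r\ge0$, with the
following properties. Let $\Omega$ be the variety of cuspidal supports of the
representations
\begin{equation}\label{family}
\tau_1\nu^{s_1}\times\cdots\times\tau_r\nu^{s_r}\rtimes\sigma_1,
\qquad s_i\in\C ;
\end{equation}
it is smooth and irreducible of dimension $r$.
\begin{enumerate}
\item Any two nonzero subrepresentations of $Y$ have nonzero intersection. In
particular $Y$ is indecomposable.
\item $\End_{G(W)}(Y)=\cO(\Omega)$, and the Bernstein centre maps onto this ring.
\item $Y$ is torsion free over $\cO(\Omega)$, and its fibre at a general point
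is the irreducible representation \eqref{family}.
\item $\sigma_1$ depends only on $\pi$ and on the core of $Y$. It is a whole
Bernstein component of the Bessel module of $\pi$ for $W_1$.
\item $\pi$ is determined by $\sigma_1$ and its own cuspidal support.
\end{enumerate}
\end{thm}

We call $\sigma_1$ the \emph{first descent} of $\pi$ along the core. It plays the
role of the highest derivative for $\GL_n$. Theorem \ref{descent} gives its
Jacquet modules in terms of those of $\pi$.

\begin{cor}\label{sub}
For irreducible representations $\pi$ of $G(V)$ and $\sigma$ of $G(W)$, the
following are equivalent.
\begin{enumerate}
\item $\sigma$ is a subrepresentation of $\pi_\psi$.
\item $\sigma$ is a whole Bernstein component of $\pi_\psi$.
\item $\sigma$ is a quotient of $\pi_\psi$, and no Bessel module of $\pi$ for a
smaller space has an irreducible quotient with the same core.
\end{enumerate}
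\end{cor}

For the torus of \cite{PT} we get the module up to isomorphism in all ranks. The
case $n=2$ can be read off from \cite{RS,RW}.

\begin{cor}\label{torus}
Let $\pi$ be an irreducible representation of the split group
$\GSpin_{2n+1}(k)$ with central character $\omega$, and let $K=k\oplus k$. If
$\pi$ is generic, then $\pi_\psi\cong\ind_{k^*}^{K^*}\omega$. Otherwise
$\pi_\psi$ is zero, or a character $\chi=\bar\chi$, or $\chi\oplus\bar\chi$ with
$\chi\ne\bar\chi$, where $\bar\chi$ is the conjugate of $\chi$.
\end{cor}

The next theorem is the form that the Gross--Prasad conjecture takes for
submodules. Let $\St_a$ be the $a$-dimensional irreducible representation of
the factor $\SL_2(\C)$ of $W_k'=W_k\times\SL_2(\C)$, and let $\rho$ run over the
irreducible representations of $W_k$.

\begin{thm}\label{generic}
Let $\pi$ be an irreducible representation of $\SO(V)$ in a generic $L$-packet,
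with parameter $\phi$. An irreducible representation $\sigma$ of $\SO(W)$, with
parameter $\phi'$, is a subrepresentation of $\pi_\psi$ if and only if
\begin{enumerate}
\item $\phi'$ is discrete, i.e., a multiplicity free sum of irreducible
representations of the same type (orthogonal or symplectic) as $\phi'$;
\item $\pi$ and $\sigma$ are the members of their packets picked out by the
epsilon factors of Gross and Prasad;
\item for every summand $\rho\otimes\St_b$ of $\phi'$ with $b\ge2$, the
representation $\rho\otimes\St_{b-1}$ is a summand of $\phi$.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{main} and its corollaries do not use the local Langlands
correspondence. Theorem \ref{generic} uses it in the same way as \cite{W,MW}.
Two things are not done here. For $r\ge1$ we do not in general identify the
lattice $Y$ inside its generic fibre, and outside generic $L$-packets we give no
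closed formula for the parameter of $\sigma_1$.
\end{rem}

The proofs run as follows. Mackey theory gives two exact sequences, one for the
Bessel module of an induced representation, and one for the Jacquet module of a
Bessel module. Comparing them, we prove an analogue of the existence of the
Kirillov model for representations with a supercuspidal Bessel model. A general
$\pi$ embeds in a representation induced from one of these. Counting the
embeddings shows that the first descent is irreducible, and that no other
submodule of finite length has the same core. Theorem \ref{main} follows by
localisation, and Theorem \ref{generic} by a calculation of root numbers.

\section{Bessel modules of induced representations}

\subsection{Notation}\label{notation}
Representations are smooth and complex, and $k^*$ acts through a fixed character
$\omega$, or through $\omega^{-1}$ on the second member of a pairing. Parabolic
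subgroups of $G(V)$ are the stabilisers of isotropic flags; in particular
$G(\HH)$ has no supercuspidal representation. Induction and Jacquet functors are
normalised. We use the geometric lemma, second adjointness and the Bernstein
centre \cite{BZ,BD}, which pass from $\GSpin(V)$ to $G(V)$ by Clifford theory.

Define $V_d$ by $V=V_d\oplus\HH^d$. The stabiliser of an isotropic subspace $X$
of dimension $d$ has Levi subgroup $\GL(X)\times G(V_d)$, where we lift $\GL(X)$
so that it fixes the line $\wedge^dX$ pointwise under left multiplication in the
Clifford algebra.

A \emph{letter} is an irreducible supercuspidal representation $\tau$ of some
$\GL_d(k)$, and a \emph{word} is a sequence of letters. Put
$$\tau^+=\tau\nu^{1/2},\qquad \tau^*=\tau^\vee\otimes(\omega^{-1}\circ\det),$$
and define $u^+$ for a word $u$ letter by letter. The nontrivial Weyl element
takes $\tau\boxtimes\pi$ to $\tau^*\boxtimes\pi$, with one exception. If
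$\omega(-1)=-1$ and $d$ is odd, $\pi$ gets twisted by the character $\sgn$ of
$G(V_d)/\GSpin(V_d)$. In that case $\tau$ and $\tau^*$ lie in different inertial
classes, as their central characters differ at $-1$. We choose one class from
each such pair, and on it we build a twist by $\sgn$ into the induction and
Jacquet functors. This removes the exception, and makes the core well defined.

The cuspidal supports of rank $n$ with a given core now form the symmetric power
${\rm Sym}^n\mathcal X$, where $\mathcal X$ is the set of letters modulo
$\tau\sim\tau^*$, a disjoint union of smooth affine curves. Regular functions on
its components are generated by the sums $\sum_a f(\tau_a)$. This has two
consequences.
\begin{enumerate}
\item[(Z1)] The Bernstein centre of a block of
$\GL_{d_1}\times\cdots\times\GL_{d_n}\times G(V')$, supercuspidal on the
$\GL_{d_a}$, is generated by those of the $\GL_{d_a}$ and that of $G(V)$.
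\item[(Z2)] Adding a fixed cuspidal support is a closed embedding
${\rm Sym}^r\mathcal X\to{\rm Sym}^n\mathcal X$.
\end{enumerate}

Let $T$ be an inertial class of letters. The corresponding block of $\GL_d(k)$ is
the category of $\cO(T)$-modules. We write $J_T\pi$ for the part of the Jacquet
module in this block, viewed as a representation of $G(V_d)$ with an action of
$\cO(T)$. If $\pi$ has finite length, then $J_T\pi=\bigoplus_{\tau\in T}J_\tau\pi$,
and $J_\tau\pi$ carries a nilpotent operator $x$, the local coordinate
$\tau\nu^x$ of $T$. The right adjoint of $J_\tau$ is
$I_\tau A=\tau\nu^x\rtimes A$. Iterating, we get $J_u$ and $I_u$ for a word $u$,
and $J_T$ for a product $T$ of inertial classes.

We shall need to let $W$ be larger than $V$. So we consider all pairs $(V,W)$ for
which $V\oplus(-W)$ is Witt equivalent to a line, and let $R$ be the Bessel
subgroup of the larger group. Put $B_W(\pi)=\pi_\psi$ if $\dim W<\dim V$, and
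$B_W(\pi)=\ind_R^{G(W)}(\pi\otimes\psi^{-1})$ otherwise. This functor is exact. For
a representation $\sigma$ of $G(W)$, put
$H_i(\pi,\sigma)=H_i(R/k^*,\pi\otimes\sigma\otimes\psi^{-1})$. By Shapiro's lemma,
\begin{equation}\label{sym}
H_i(\pi,\sigma)=H_i(\O(W),B_W(\pi)\otimes\sigma)
=H_i(\O(V),\pi\otimes B_V(\sigma)).
\end{equation}

If $\omega(-1)=-1$, then on an even dimensional space the product of the vectors
of an orthogonal basis intertwines every representation with its twist by
$\sgn$. One of $V,W$ has even dimension, so
$B_W(\pi\otimes\sgn)\cong B_W(\pi)\otimes\sgn\cong B_W(\pi)$ naturally. Hence the
convention made above does not affect the formulas which follow.

\subsection{Codimension one}
Suppose that $V=W\oplus D$, and let $\Pi$ be a representation of
$\GL_d(k)\times G(V_d)$. The group $G(W)$ has at most two orbits on the isotropic
subspaces $X\subset V$ of dimension $d$.
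\begin{enumerate}
\item $X\subset W$. This orbit is closed, and gives the quotient
$\Ind(\nu^{1/2}B_{W_d}\Pi)$ of $\Ind\Pi$.
\item $X\not\subset W$. This orbit is open. The stabiliser maps, with unipotent
kernel, onto the product of $G(V_d)$ and the mirabolic subgroup of $\GL_d(k)$.
\end{enumerate}
In the second case, filter $\Pi$ under the mirabolic subgroup by its
Bernstein--Zelevinsky derivatives $\Pi^{(i)}$, and induce in stages. We find that
$B_W(\Ind\Pi)$ has a natural increasing filtration with successive quotients
\begin{equation}\label{pieces}
\Ind_{\GL_j\times G(W_j)}^{G(W)}\big(\nu^{1/2}B_{W_j}(\Pi^{(d-j)})\big),
\qquad j=0,1,\dots,d,
\end{equation}
a term being omitted if $W_j$ does not exist. For orthogonal groups this is the
calculation of \cite[\S1]{MW};  see also \cite[\S15]{GGP}. For $G(V)$ the orbits
and modulus characters are the same, and our lifts of the groups $\GL(X)$ are
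compatible with all the inclusions involved.

\subsection{Arbitrary codimension}
We reduce to codimension one by inducing from auxiliary characters, a device
taken from \cite{GGP,MW}.

\begin{lem}\label{pad}
Let $\pi$ and $\sigma$ lie in fixed Bernstein components. For characters
$\alpha$ of $k^*$ outside finitely many inertial classes, there are natural
isomorphisms $H_i(\alpha\rtimes\pi,\sigma)\cong H_i(\pi,\sigma)$. The same holds in
the second variable.
\end{lem}

\begin{proof}
Take all auxiliary characters outside the inertial classes that occur in the
contragredient of the other variable. If $\dim V+2l=\dim W+1$, apply
\eqref{pieces} to $\alpha_1\times\cdots\times\alpha_l\rtimes\pi$. Only the piece
$j=0$ meets the Bernstein component of $\sigma^\vee$, and
$\alpha_1\times\cdots\times\alpha_l$ has a one dimensional Whittaker quotient. So
$$H_i(\alpha_1\times\cdots\times\alpha_l\rtimes\pi,\sigma)\cong H_i(\pi,\sigma).$$
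Applying this to both $\pi$ and $\alpha\rtimes\pi$ proves the lemma when
$\dim V<\dim W$. If $\dim V>\dim W$, use the case just proved in the second
variable to enlarge $W$ to dimension $\dim V+1$. This changes neither side, and
the first case then applies.
\end{proof}

Now let $(V,W)$ be any pair. We may assume that $\Pi$ lies in one Bernstein
component. Let $\sigma$ be a Bernstein component of the regular representation
$C_c^\infty(G(W),\omega^{-1})$. It is projective, and $H_0(\pi,\sigma)$, with the
second action of $G(W)$, is the corresponding component of $B_W(\pi)$.

Induce either $\sigma$, or the second factor of $\Pi$, from auxiliary characters
until we are in codimension one. These characters commute past the $\GL_d$
factor of $\Pi$, so by Lemma \ref{pad} the space $H_0(\Ind\Pi,\sigma)$ is unchanged.
Compute the homology of the pieces of the resulting filtration by Frobenius
reciprocity,
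\begin{equation}\label{frob}
H_i(G/k^*,\Ind A\otimes\sigma)=H_i(M/k^*,A\otimes\Jac\sigma),
\end{equation}
for a Levi subgroup $M$ of $G$. The only part of the Jacquet module which
contributes is that in which no auxiliary character lies in $\GL_j$. On this
part, Lemma \ref{pad} removes the auxiliary characters again. So we obtain the
homology of the representations \eqref{pieces} for the original pair against the
original $\sigma$. It vanishes in positive degrees, and hence the filtration
passes to $H_0$. We have proved the following.

\begin{prop}\label{mackey}
For every pair $(V,W)$, the representation $B_W(\Ind\Pi)$ has a natural
filtration with successive quotients \eqref{pieces}. In particular, for a letter
$\tau$ of $\GL_d(k)$ there is a natural exact sequence
\begin{equation}\label{M1}
0\to B_W(A)\to B_W(I_\tau A)\to I_{\tau^+}B_{W_d}(A)\to0 .
\end{equation}
\end{prop}

\subsection{Jacquet modules}
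Let $\Sigma$ be the part of the regular representation of $\GL_d(k)\times G(W_d)$
whose first factor lies in the block contragredient to $T$. By \eqref{sym} and
\eqref{frob}, $H_0(\pi,\Ind\Sigma)=J_TB_W(\pi)$. Apply Proposition \ref{mackey} to
$B_V(\Ind\Sigma)$. Only $j=0$ and $j=d$ occur. As $\Sigma$ is projective,
\eqref{sym} and \eqref{frob} show that neither piece has higher homology against
$\pi$.

The piece $j=d$ gives $\nu^{1/2}B_{W_d}(J_T\pi)$. The piece $j=0$ gives the tensor
product of $B_{W_d}(\pi)$ with the $T$-component of the Gelfand--Graev
representation of $\GL_d(k)$, which corresponds to the free module $\cO(T)$. This
yields the second exact sequence.

\begin{prop}
There is a natural $\cO(T)$-linear exact sequence
\begin{equation}\label{M2}
0\to\cO(T)\otimes B_{W_d}(\pi)\to J_TB_W(\pi)\to\nu^{1/2}B_{W_d}(J_T\pi)\to0 .
\end{equation}
\end{prop}

\section{Representations with a supercuspidal Bessel model}

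Fix irreducible supercuspidal representations $\pi_0$ of $G(V_0)$ and $\sigma_0$
of $G(W_0)$; from here on $V_0$ and $W_0$ denote these two spaces. Let $V$ and $W$
run through the Witt towers above them. Representations of $G(V)$ will have core
$\pi_0$, and $B(\pi)$ will denote the part of $B_W(\pi)$ with core $\sigma_0$. The
functor
$$\Wh(\pi)=\Hom_{G(W_0)}(\sigma_0,B_{W_0}(\pi))$$
is exact. For $W_0=0$ it is the Whittaker functor. By \eqref{M1},
\begin{equation}\label{hered}
\Wh(I_\tau A)=\Wh(A).
\end{equation}
Iterating \eqref{M2} gives the next lemma.

\begin{lem}\label{words}
Let $\pi$ have finite length. The Jacquet module of $B(\pi)$ on
$T_1\times\cdots\times T_n\times\{\sigma_0\}$ has a finite filtration with successive
quotients
$$\Wh(J_u\pi)\otimes\cO\Big(\prod_{a\notin I}T_a\Big),\qquad
I\subset\{1,\dots,n\},\quad u\in\prod_{a\in I}T_a .$$
This quotient is supported where the coordinates in $I$ are equal to $u^+$. In
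particular, the Bernstein components of $B(\pi)$ are finitely generated, and they
vanish if $\Wh(\pi_0)=0$.
\end{lem}

Emory and Takeda \cite{ET}, extending \cite{AGRS}, proved that
$\dim\Hom_{G(W)}(\pi,\sigma)\le1$ for irreducible $\pi,\sigma$ when $V=W\oplus D$. It
follows that $\dim\Wh(\pi_0)\le1$, cf.\ \cite{Y}. Indeed, by \eqref{sym} we may
assume that $\dim V_0<\dim W_0$. We then apply \eqref{hered} to an irreducible
$\tau\rtimes\pi_0$ on the space of dimension $\dim W_0+1$.

We assume from now on that $\dim\Wh(\pi_0)=1$. By \eqref{hered}, for each cuspidal
support $t$ there is exactly one irreducible representation $\pi_t$ with
$\Wh(\pi_t)\ne0$, and $\dim\Wh(\pi_t)=1$.

Let $Z_t$ be the completion of the Bernstein centre at $t$. Let $P_t$ be the
projective cover of $\pi_t$ among inverse limits of representations of finite
length, that is, among finitely generated modules for the completed Hecke
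algebra. Our functors extend to these by passage to the limit. On
representations with cuspidal support $t$ we have $\Wh=\Hom(P_t,-)$. The
following is the analogue of a theorem of Bushnell and Henniart \cite{BH}.

\begin{lem}\label{end}
$\End(P_t)=Z_t$.
\end{lem}

\begin{proof}
Choose a word $w=(\tau_1,\dots,\tau_n)$ such that $\pi_t$ is a quotient of
$I_w\pi_0$. Put $S=\C[[x_1,\dots,x_n]]$. By second adjointness,
$P=I_w(S\otimes\pi_0)$ is projective, so it has $P_t$ as a direct summand. Hence
$\End(P_t)$ acts faithfully and $S$-linearly on $\Hom(P_t,P)=\Wh(P)=S$, and is a
subring of $S$ containing $Z_t$.

Let $g$ be a signed permutation fixing $w$. The standard intertwining operator,
with its denominators cleared, is a $g$-semilinear endomorphism of $P$ which is
invertible over the fraction field of $S$. Its action on $\Hom(P_t,P)$ commutes
with $\End(P_t)$. So $\End(P_t)$ is fixed by all such $g$, and their ring of
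invariants is $Z_t$.
\end{proof}

Call a representation of finite length \emph{nondegenerate} if none of its nonzero
subrepresentations is killed by $\Wh$. For $\GL_2$, the next proposition amounts to
the fact that the split torus has no eigenvector in a generic representation.

\begin{prop}\label{kirillov}
If $A$ is nondegenerate, then $B(A)$ has no irreducible subrepresentation of
positive rank.
\end{prop}

\begin{proof}
\emph{Step 1.} We reduce to rank one. First, $J_\tau A$ is nondegenerate.
Otherwise it has an irreducible subrepresentation $A'$ killed by both $\Wh$ and
$x$. Second adjointness gives a nonzero map $\tau^*\rtimes A'\to A$, whose image is
killed by $\Wh$ because of \eqref{hered}. This is a contradiction.

Now let $\sigma\subset B(A)$ be irreducible of rank $n\ge1$, and choose $\tau$ with
$J_{\tau^+}\sigma\ne0$. This is a torsion $\cO(T)$-module, so by \eqref{M2} it embeds
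in $B(J_\tau A)$, and it has rank $n-1$. Thus it suffices to exclude $n=1$.

Let $F(A)$ be the Jacquet module of $B(A)$ on $T\times\{\sigma_0\}$, completed at
$\tau^+$, with local coordinate $y$. The functor $F$ is exact, and \eqref{M2} reads
\begin{equation}\label{F}
0\to\Wh(A)[[y]]\to F(A)\to\Wh(J_\tau A)\to0,
\end{equation}
where $y$ acts as $x$ on the last term. We shall prove that $F(A)$ is torsion free,
by induction on the rank of $A$. We may assume that $A$ has a single cuspidal
support $t$ and that $J_\tau A\ne0$. Then $t$ is obtained by adding $\tau$ to a
cuspidal support $t'$. Put $A'=\pi_{t'}$. By induction $F(A')$ is free of rank one.

\medskip
\noindent\emph{Step 2.} For any $A$ of finite length, $F(A)[1/y]=\Wh(A)((y))$. Lift an
element of $\Wh(J_\tau A)$ to $F(A)$ and take the coefficient of $y^{-1}$. This
defines a natural transformation
$${\rm res}:\Wh\circ J_\tau\to\Wh .$$
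The unit of second adjointness embeds $A'$ in $J_\tau(\tau^*\rtimes A')$. Let $v_0$ be
the image of a nonzero vector of $\Wh(A')$. We claim that ${\rm res}(v_0)\ne0$.

Put $\hat A=\tau^*\nu^{-s}\rtimes A'$ with $s$ a formal variable, and
$S=\C[[s,y]]$. Let $C=S/(y+s)$ if $\tau=\tau^*$, and $C=0$ otherwise. The Jacquet
module of $\tau^*\nu^{1/2-s}\rtimes\sigma_0$ involves the two letters
$\tau^*\nu^{1/2-s}$ and $\tau\nu^{s-1/2}$. So \eqref{M1} gives
\begin{equation}\label{F2}
0\to F(A')[[s]]\to F(\hat A)\to C\to0 .
\end{equation}
The torsion submodule of $F(\hat A)$ therefore embeds in $C$. If $\tau=\tau^*$, the
standard intertwining operator gives an automorphism of $F(\hat A)[1/s]$ which is
semilinear for $s\mapsto-s$. Then the torsion is killed, after inverting $s$, by
$y-s$ as well as by $y+s$. As $C$ has no $s$-torsion, we conclude that
$F(\hat A)$ is torsion free of rank one in all cases.

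Let $b$ generate $\Wh(\hat A)[[y]]\cong S$, and let $b'$ generate
$\Wh(A')[[s,y]]\subset F(A')[[s]]$. By \eqref{F} and \eqref{F2}, the module
$F(\hat A)/Sb'$ has a filtration with quotients $\Wh(J_\tau A')[[s]]$ and $C$. On the
other hand $F(\hat A)/Sb=\Wh(J_\tau\hat A)$. By the geometric lemma and \eqref{hered},
this has the submodule $Sv\cong S/(y-s)$ given by the unit, with $v$ specialising
to $v_0$. The remaining quotients are again $\Wh(J_\tau A')[[s]]$ and $C$.

Comparing lengths at the primes of height one in the factorial ring $S$, we get
$$b=(\text{unit})\cdot(y-s)\,b' .$$
So the image of $b'$ in $\Wh(J_\tau\hat A)$ is killed by $y-s$. Since $y-s$ is injective
on $\Wh(J_\tau A')[[s]]$ and on $C$, this image lies in $Sv$. Now put $s=0$. A multiple
of $v_0$ lifts to a unit times $y^{-1}b$, which proves the claim.

\medskip
\noindent\emph{Step 3.} By second adjointness, on representations with cuspidal
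support $t$ the functor $\Wh\circ J_\tau$ is represented by
$Q=\tau^*\nu^{-x}\rtimes P_{t'}[[x]]$. By Yoneda's lemma there is $c\in\Wh(Q)$ such that
$${\rm res}(f)=\Wh(f)(c)\qquad\text{for all } f:Q\to A .$$
By \eqref{hered} and Lemma \ref{end}, $\Wh(Q)$ is free of rank one over the local ring
$Z_{t'}[[x]]$. Step 2 says that $c$ is nonzero modulo the maximal ideal. So $c$ is a
generator, and by (Z1) it generates $\Wh(Q)$ over $Z_t[x]$.

Let $f$ be the image in $\Wh(J_\tau A)$ of a torsion element of $F(A)$. Then
${\rm res}(x^if)=0$ for all $i\ge0$. As $\Wh(f)$ is $Z_t$-linear, it follows that
$\Wh(f)=0$. So the image of $f:Q\to A$ is killed by $\Wh$, and $f=0$ since $A$ is
nondegenerate. The torsion element thus lies in $\Wh(A)[[y]]$, and is zero.
\end{proof}

\section{The first descent}

Let $\pi$ be irreducible with core $\pi_0$. Let $n$ be the least length of a word $u$
with $\Wh(J_u\pi)\ne0$; such words exist because $\Wh(\pi_0)\ne0$. By Lemma
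\ref{words}, $B(\pi)$ has no component of rank less than $n$. Let $D(\pi)$ be the sum of
its components of rank $n$, over all $W$ in the tower. By the same lemma $D(\pi)$ is
nonzero of finite length, and
\begin{equation}\label{JD}
J_{u^+}D(\pi)=\Wh(J_u\pi)\otimes\sigma_0
\qquad\text{for all words $u$ of length $n$.}
\end{equation}

\begin{thm}\label{descent}
With this notation,
\begin{enumerate}
\item $D(\pi)$ is irreducible; in particular it lives on a single group $G(W)$;
\item as $W$ runs through the tower, $D(\pi)$ is the only irreducible
subrepresentation of $B(\pi)$;
\item if $\pi'$ is irreducible with the same cuspidal support as $\pi$, and
$D(\pi')\cong D(\pi)$, then $\pi'\cong\pi$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a word $u$ of length $n$ with $\Wh(J_u\pi)\ne0$. Let $t$ and $t'$ be the cuspidal
supports of $\pi$ and $J_u\pi$, and $\m$ the maximal ideal of $Z_t$. Put
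$$\Lambda=Z_{t'}[[x_1,\dots,x_n]]\big/\m\,Z_{t'}[[x_1,\dots,x_n]] .$$
This is a finite dimensional algebra, and by (Z1) it is a quotient of
$\C[x]=\C[x_1,\dots,x_n]$.

Consider the representations of finite length with cuspidal support $t'$, equipped
with commuting nilpotent operators $x_a$, and killed by $\m$. They form the category
of modules over a finite dimensional algebra. It contains $J_u\pi$, since $\m$ kills
$\pi$. In this category $\Wh$ is represented by $P_{t'}[[x]]/\m$, whose endomorphism
ring is $\Lambda$ by Lemma \ref{end}. So the injective hull $E$ of $\pi_{t'}$ satisfies
$$\Hom(-,E)=\Wh(-)^*,\qquad \Wh(E)=\Lambda^* .$$
The largest subrepresentation of $E$ killed by $\Wh$ is stable under the $x_a$, hence
zero. Thus $E$ is nondegenerate. By Frobenius reciprocity,
\begin{equation}\label{count}
\Hom(\pi,I_uE)=\Wh(J_u\pi)^* .
\end{equation}

By \eqref{M1}, $B(I_uE)$ has a filtration with quotients $I_{v^+}B(E)$, where $v$ runs
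over the subwords of $u$. The top quotient corresponds to $v=u$; let $q$ be the
projection onto it. Suppose that an irreducible representation of rank $l$ embeds in
$I_{v^+}B(E)$. Frobenius reciprocity gives a nonzero subrepresentation of $B(E)$ of finite
length and of rank $l-{\rm length}(v)$. By Proposition \ref{kirillov},
$l={\rm length}(v)$.

Now let $\sigma\subset B(\pi)$ be irreducible, on any $W$. Its rank is at least $n$. A
nonzero map $f:\pi\to I_uE$ is injective, so $B(f)$ embeds $\sigma$ in $B(I_uE)$. By the
last paragraph, $\sigma$ has rank exactly $n$, so that $\sigma\subset D(\pi)$, and
$q\circ B(f)$ is nonzero on $\sigma$. Hence $f\mapsto q\circ B(f)|_\sigma$ is an injective
linear map
\begin{equation}\label{inj}
\Hom(\pi,I_uE)\longrightarrow\Hom(\sigma,I_{u^+}B(E))=\Hom_{\C[x]}(M,\Lambda^*),
\end{equation}
where $J_{u^+}\sigma=M\otimes\sigma_0$. As $\Lambda$ is a quotient of $\C[x]$, the last
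space has dimension at most $\dim M$. By \eqref{count},
$\dim\Wh(J_u\pi)\le\dim M$. In view of \eqref{JD}, this means that
$J_{u^+}(D(\pi)/\sigma)=0$. Since this holds for every $u$, we get $D(\pi)=\sigma$. This
proves (1) and (2).

For (3), suppose that $\pi'\not\cong\pi$. A map $\pi\oplus\pi'\to I_uE$ is injective on
the sum of the summands on which it is nonzero. So if the map is nonzero, the induced
map on Bessel modules is nonzero on the diagonal copy of $\sigma$ in
$D(\pi)\oplus D(\pi')$. Thus \eqref{inj} stays injective with $\pi\oplus\pi'$ in place of
$\pi$. This gives $2\dim M\le\dim M$, which is impossible.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\sigma_0$ be the core of $Y$. By Lemma \ref{words}, $\Wh(\pi_0)\ne0$. Put
$\sigma_1=D(\pi)$. Let $Y'$ be a nonzero subrepresentation of $Y$.

Regard the Jacquet modules of $Y'$ as coherent sheaves on the varieties
$T_1\times\cdots\times T_n$. By Lemma \ref{words}, each of their associated subvarieties is
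obtained by fixing some coordinates and leaving the others free. Let $r$ be the largest
number of free coordinates which occurs. By Nakayama's lemma, a word lies in the support
if and only if it occurs in the Jacquet module of an irreducible subquotient of $Y'$. In
such a word, adjacent letters $\tau,\tau'$ may be exchanged unless
$\tau'=\tau\nu^{\pm1}$. So letters in general position can be moved to the front. Hence
there is a product $T$ of $r$ inertial classes such that $J_TY'$ is not a torsion
$\cO(T)$-module.

By \eqref{M2}, $J_TY$ contains $\cO(T)\otimes Y_1$ with torsion quotient, where $Y_1$ is a
Bernstein component of $B_{W_1}(\pi)$ for some $W_1\subset W$. So $J_TY'$ meets
$\cO(T)\otimes Y_1$ in a nonzero submodule, whose support has dimension at most $r$. If
$Y_1$ had no irreducible subrepresentation, all its associated subvarieties would have
positive dimension, and those of $\cO(T)\otimes Y_1$ would have dimension greater than $r$.
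Therefore $Y_1$ has an irreducible subrepresentation, and $Y_1=\sigma_1$ by Theorem
\ref{descent}. With that theorem, this proves (4) and (5). It also gives
\begin{equation}\label{genfib}
J_TY'\otimes_{\cO(T)}\C(T)=J_TY\otimes_{\cO(T)}\C(T)=\C(T)\otimes\sigma_1 .
\end{equation}

For general $w\in T$ the representation $I_w\sigma_1$ is irreducible, and is unchanged by
signed permutations of $w$. By \eqref{genfib} and Frobenius reciprocity it is a quotient
of $Y'$. So \eqref{genfib} holds for every signed permutation of $T$. Up to these, $T$ is
determined by $\sigma_1$ and the Bernstein component of $Y$. Thus one $T$ serves for all
nonzero $Y'$. Since $J_T$ is exact, (1) follows.

The variety $\Omega$ is the quotient of $T$ by the signed permutations preserving it. It is
a component of ${\rm Sym}^r\mathcal X$, hence smooth. An endomorphism $f$ of $Y$ acts on
\eqref{genfib} by a scalar $c_f\in\C(T)$. If $c_f=0$, then \eqref{genfib} shows that
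$f(Y)=0$. The scalar $c_f$ preserves a finitely generated $\cO(T)$-lattice, so it lies in
$\cO(T)$. For general $w$, the number $c_f(w)$ is the scalar by which $f$ acts on the line
$\Hom(Y,I_w\sigma_1)$. Hence $c_f$ is invariant under signed permutations, and $\End(Y)$
embeds in $\cO(\Omega)$. By (Z2), the Bernstein centre already maps onto $\cO(\Omega)$. This
proves (2).

If $z\in\cO(\Omega)$ is nonzero, its kernel on $Y$ cannot satisfy \eqref{genfib}, so $Y$ is
torsion free. Finally, let $w\in T$ be general, and let $\bar Y$ be the fibre of $Y$ at its
image. The map $T\to\Omega$ is \'etale at $w$, so $J_w\bar Y=\sigma_1$. No irreducible
subquotient of $\bar Y$ is killed by $J_w$. Indeed, a letter $\tau$ in general position can
be moved anywhere in a word, and in the last place it can be replaced by $\tau^*$, as
$\tau\rtimes\sigma_0$ is irreducible. Thus $\bar Y$ is irreducible, and equals
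$I_w\sigma_1$. This proves (3). \qed

\section{Applications}

\begin{proof}[Proof of Corollary \ref{sub}]
Theorem \ref{descent} shows that (1) and (2) are both equivalent to $\sigma$ being the first
descent $\sigma_1$ along its core. By Theorem \ref{main}, a nonzero component with this core
either is $\sigma_1$, or lives on a strictly larger space. As $\sigma_1$ is a direct summand,
and so a quotient, of its Bessel module, (3) is also equivalent to $\sigma=\sigma_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
Extend $\pi$ to $G(V)$. Here $W=\HH$, so the only core is the character $\omega$ of
$G(0)=k^*$, and $\Wh$ is the Whittaker functor. If $\pi$ is generic, Lemma \ref{words} and
the proof of Proposition \ref{kirillov} show that each Bernstein component of
$\pi_\psi|_{K^*}$ is a finitely generated torsion free module of rank one over a ring of
Laurent polynomials in one variable. It is therefore free, which is the assertion.

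If $\pi$ is not generic and $\pi_\psi\ne0$, then $D(\pi)$ has rank one, and
$\pi_\psi=D(\pi)$. This is an irreducible representation of $G(W)$, a group containing $K^*$
with index two.
\end{proof}

\begin{rem}
Theorem \ref{main} also determines the cuspidal supports of the irreducible quotients of
$\pi_\psi$. By Nakayama's lemma, those of $Y$ are exactly the points of $\Omega$.
\end{rem}

\section{Theorem \ref{generic}}

We now take $\omega$ trivial, so that our groups are the $\O(V)$.

\subsection{Root numbers}
Let $\delta$ be a sum, of even dimension, of irreducible summands of $\phi$ of the same type
as $\phi$. Put
$$e_{\phi'}(\delta)=\epsilon(\delta\otimes\phi')\,
\det\delta(-1)^{\dim\phi'/2}\,\det\phi'(-1)^{\dim\delta/2},$$
and define $e_\phi$ symmetrically. These are characters of the component groups. Let
$\eta_\pi,\eta_\sigma$ be the characters labelling $\pi,\sigma$, normalised as in \cite{GGP}.
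For generic parameters, the theorem of \cite{W,MW} says that the Vogan packet contains exactly
one pair with a Bessel functional, that the functional is unique up to scalars, and that the
pair is given by
$$\eta_\pi=e_{\phi'},\qquad \eta_\sigma=e_\phi .$$
This is condition (2) of Theorem \ref{generic}. It is also shown in \cite{MW} that the standard
modules of a generic packet are irreducible.

For irreducible self-dual $\rho,\rho'$ with $\rho\otimes\St_a\otimes\rho'\otimes\St_b$
symplectic, the Clebsch--Gordan formula gives
$$\epsilon(\rho\otimes\St_a\otimes\rho'\otimes\St_b)=\epsilon(\rho\otimes\rho')^{ab}\cdot
\begin{cases}(-1)^{\min(a,b)}&\text{if }\rho\cong\rho',\\ 1&\text{otherwise.}\end{cases}$$
Combine this with $\epsilon(\rho\otimes\rho')^2=\det(\rho\otimes\rho')(-1)$. If
$\rho\otimes\St_{b-1}$ has multiplicity $l$ in $\phi$, and $\St_0=0$, we find that
\begin{equation}\label{e1}
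e_\phi(\rho\otimes\St_b\oplus\rho\otimes\St_{b-2})=(-1)^l .
\end{equation}

In the same way, replacing a summand $\rho\otimes\St_b$ of $\phi'$ by $\rho\otimes\St_{b-2}$
multiplies $e_{\phi'}(\delta)$ by $-1$ for each summand $\rho\otimes\St_{b-1}$ of $\delta$.
Removing two equal summands changes nothing. These operations reduce a discrete $\phi'$ to a
multiplicity free representation $\phi'_*$ of $W_k$. It is the sum of those $\rho$ for which
$\phi'$ has an odd number of summands $\rho\otimes\St_b$ with $b$ odd. Therefore
\begin{equation}\label{e2}
e_{\phi'}(\delta)=e_{\phi'_*}(\delta)\prod_{\rho\otimes\St_a\subset\delta}
(-1)^{\#\{b>a\,:\,\rho\otimes\St_b\subset\phi'\}} .
\end{equation}

Call a discrete $\phi'$ \emph{adapted} to $\pi$ if $e_{\phi'}=\eta_\pi$ and condition (3) of
Theorem \ref{generic} holds. Under (3), to give the summands of $\phi'$ with $b\ge2$ is the same
as to give the parities
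$$\#\{b>a:\rho\otimes\St_b\subset\phi'\}\bmod 2$$
for the summands $\rho\otimes\St_a$ of $\phi$ of the same type as $\phi$. The summands with $b=1$
are then determined by $\phi'_*$. So \eqref{e2} gives the following lemma, together with a recipe
for writing down the adapted parameters.

\begin{lem}\label{adapted}
For each $\phi'_*$ there is exactly one adapted parameter, unless $\phi$ is orthogonal and has an
irreducible orthogonal summand of odd dimension. In that case there are exactly two.
\end{lem}

We also use the following known facts; see \cite{M,X}, and \cite{MR} for groups which are not
quasi-split. We identify $\rho$ with a letter, and take it to be unitary.
\begin{enumerate}
\item[(a)] If $\pi$ is tempered, $x$ is real, and $J_{\rho\nu^x}\pi\ne0$, then
$\rho\otimes\St_{2x+1}\subset\phi$.
\item[(b)] Let $\sigma$ be a discrete series, and $\rho\otimes\St_b\subset\phi'$ with $b\ge2$. Then
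$J_{\rho\nu^{(b-1)/2}}\sigma=0$ if and only if $\rho\otimes\St_{b-2}\subset\phi'$ (automatic for
$b=2$) and $\eta_\sigma(\rho\otimes\St_b\oplus\rho\otimes\St_{b-2})=-1$.
\item[(c)] The infinitesimal parameter of $\sigma$ is that of its cuspidal support. So $\phi'_*$
depends only on the core of $\sigma$.
\item[(d)] For $V\ne0$ of even dimension, an irreducible representation of $\O(V)$ stays
irreducible on $\SO(V)$ if and only if its parameter has an irreducible orthogonal summand of odd
dimension.
\end{enumerate}

\subsection{The proof}
Let $\tilde\pi$ be an irreducible representation of $\O(V)$ containing $\pi$. By Clifford theory,
$\sigma$ is a subrepresentation (resp.\ quotient) of $\pi_\psi$ if and only if some irreducible
representation $\tilde\sigma$ of $\O(W)$ containing $\sigma$ is a subrepresentation (resp.\ quotient)
of $\tilde\pi_\psi$. For $\dim V$ even we use here that $-1\in\O(W)$ identifies the Bessel modules
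of $\pi$ and of its outer conjugate. Recall also that $\tilde\sigma$ is self-dual.

\medskip
\noindent\emph{The conditions are necessary.} Suppose that $\tilde\sigma\subset\tilde\pi_\psi$, so
that $\tilde\sigma=D(\tilde\pi)$ for its core. Write $\tilde\pi=\vartheta\rtimes\pi'$ with $\pi'$
tempered and $\vartheta$ an irreducible generic representation of a general linear group. In
Proposition \ref{mackey}, the pieces with $j>0$ have rank larger than that of $D(\pi')$. Hence
$\tilde\sigma=D(\pi')$.

By \eqref{JD}, every word in the Jacquet module of $\tilde\sigma$ is of the form $u^+$ with
$J_u\pi'\ne0$. The weak inequalities of Casselman's criterion for $\pi'$ become strict after the
twist by $\nu^{1/2}$. This excludes $W=\HH$, and shows that $\sigma$ is a discrete series, which is
(1). As $\tilde\sigma$ is also a quotient, (2) holds.

Suppose that $\rho\otimes\St_b\subset\phi'$ with $b\ge2$, and that
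$\rho\otimes\St_{b-1}\not\subset\phi$. By \eqref{e1} and (b),
$J_{\rho\nu^{(b-1)/2}}\tilde\sigma\ne0$. By \eqref{JD}, $J_{\rho\nu^{(b-2)/2}}\pi'\ne0$, which
contradicts (a). This proves (3).

The argument does not need $\dim W<\dim V$. So every first descent of $\tilde\pi$ has an adapted
parameter.

\medskip
\noindent\emph{The conditions are sufficient.} Assume (1)--(3). Then $\phi'$ is adapted, and some
$\tilde\sigma$ is a quotient of $\tilde\pi_\psi$. Let $\sigma_0$ be its core, and $\pi_0$ that of
$\tilde\pi$. It suffices to find a first descent of $\tilde\pi$ with parameter $\phi'$, since by the
uniqueness in the Gross--Prasad theorem it will contain $\sigma$. By (c), the first descent along
$\sigma_0$ has an adapted parameter with the same $\phi'_*$. So we are done, except in the second
case of Lemma \ref{adapted}.

In that case $\dim V$ is even, $\dim W$ is odd, and $\tilde\pi$ restricts to $\pi$ by (d). We claim
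that two distinct cores with invariant $\phi'_*$ occur in Bessel modules of $\pi_0$. If
$\pi_0\cong\pi_0\otimes\det$, take $\sigma_0$ and $\sigma_0\otimes\det$. Otherwise, by (d) and Lemma
\ref{adapted}, there are two parameters adapted to $\pi_0$ with invariant $\phi'_*$. Each of them, say
$\phi''$, gives a discrete series quotient $\sigma'$ of a Bessel module of $\pi_0$, and it remains to
see that $\sigma'$ is supercuspidal.

If it is not, then by (a) we have $J_{\rho\nu^{(b-1)/2}}\sigma'\ne0$ for some
$\rho\otimes\St_b\subset\phi''$ with $b\ge2$. The representation $\rho\otimes\St_{b-1}$ occurs exactly
once in the parameter of $\pi_0$. So \eqref{e1} and (b) force $b\ge3$ and
$\rho\otimes\St_{b-2}\not\subset\phi''$. Applying \eqref{e1} and (b) with the two groups exchanged, we
get $J_{\rho\nu^{(b-2)/2}}\pi_0\ne0$. This is absurd, and the claim is proved.

The first descents of $\tilde\pi$ along these two cores are not isomorphic. Nor do they differ by
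$\det$, for then $\pi$ would have two independent Bessel functionals for one representation of a
special orthogonal group. So their restrictions to the special orthogonal groups are distinct, and by
the Gross--Prasad theorem so are their parameters. These are the two adapted parameters with invariant
$\phi'_*$, and one of them is $\phi'$. \qed

\end{document}
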